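\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf d}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\sect}{\mathrm{Sect}}
\newcommand{\AVR}{\mathrm{AVR}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Existence and nonexistence of isoperimetric regions]{On the existence and nonexistence of isoperimetric regions in manifolds with nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge3$ and $\theta\in(0,1)$ we construct a complete metric on $\R^n$ with positive Ricci curvature, bounded geometry and asymptotic volume ratio $\theta$ that has no isoperimetric region of any volume. We also construct noncollapsed manifolds with positive and bounded sectional curvature that have no isoperimetric region. Their volume growth can exceed any given sub-Euclidean rate. This answers a question of Antonelli, Bru\`e, Fogagnolo and Pozzetta, and two questions of Antonelli.

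On the positive side, we extend the large volume existence theorem of those authors to a criterion that involves only volumes of balls of finite radius.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a smooth, complete, connected and noncompact Riemannian manifold, with $n\ge2$. We write $\dist$ for its distance, $|E|$ and $P(E)$ for the volume and the perimeter of a set $E$, and $\omega_n$ for the volume of the unit ball of $\R^n$. The \emph{isoperimetric profile} of $M$ is
\[
I(V)=I_M(V):=\inf\{P(E): E\subset M,\ |E|=V\},
\]
and a set that attains the infimum for some $V>0$ is an \emph{isoperimetric region}. We call $M$ \emph{noncollapsed} if $\inf_x|B_1(x)|>0$. When $\ric\ge0$, the \emph{asymptotic volume ratio} is $\AVR(M):=\lim_{r\to\infty}|B_r(x)|/(\omega_nr^n)$, and $M$ has \emph{Euclidean volume growth} if $\AVR(M)>0$.

Minimizing sequences may drift to infinity, and the mass they lose is described in \cite{RR,Nar,AFP}. Under $\ric\ge0$, isoperimetric regions of all volumes exist on surfaces \cite{Rit}, and on manifolds whose limits at infinity are all Euclidean \cite{MN,AFP}. Antonelli, Bru\`e, Fogagnolo and Pozzetta \cite{ABFP} proved existence for large volumes when the limits at infinity have a uniformly larger asymptotic volume ratio than $M$. They deduced it whenever $\sect\ge0$ and $\AVR(M)>0$. These results were extended to nonsmooth spaces in \cite{APPS2}; see also \cite{LRV} for convex bodies and \cite{AP,Zhu} for linear volume growth.

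In the opposite direction, Antonelli and Glaudo \cite{AG} built manifolds with $\sect>0$ and Euclidean volume growth that have no isoperimetric regions of volume less than $1$, but have them for all volumes greater than $1$. To our knowledge, no noncollapsed manifold with $\ric\ge0$ was known on which existence fails for arbitrarily large volumes.

\subsection{Main existence result}
For a Riemannian product $M=\R^k\times N$, where $0\le k\le n$, set
\[
v_\infty(r):=\liminf_{N\ni x\to\infty}|B_r((0,x))|,
\]
with $v_\infty:=+\infty$ if $N$ is compact.

\begin{thm}\label{thm:ex}
Let $M^n=\R^k\times N$ be noncollapsed with $\ric\ge0$, and let $V>0$. If
\begin{equation}\label{eq:crit}
v_\infty(r)>V\Big(1+\frac{r\,I(V)}{nV}\Big)^n\qquad\text{for some $r>0$,}
\end{equation}
then $M$ contains an isoperimetric region of volume $V$. Condition \eqref{eq:crit} holds in particular if $V=|B_R(o)|$ for some ball $B_R(o)$ and $v_\infty(r)>(1+r/R)^n|B_R(o)|$.
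\end{thm}

\begin{cor}\label{cor:ex}
Let $M$ be as in Theorem \ref{thm:ex}, and let $o\in M$.
\begin{enumerate}
\item[(i)] Suppose that every pointed measured Gromov--Hausdorff limit of $M$ along points diverging in $N$ has $\AVR\ge\theta'$, and that $|B_R(o)|<\theta'\omega_nR^n$. Then isoperimetric regions exist for all $V\ge|B_R(o)|$.
\item[(ii)] If $v_\infty(R)>2^n|B_R(o)|$ for all large $R$, then isoperimetric regions exist for all large volumes.
\end{enumerate}
\end{cor}

With $\theta'=\AVR(M)+\eps$, item (i) is \cite[Theorem 1.1]{ABFP} with an explicit threshold. Item (ii) also covers manifolds whose limits at infinity all have $\AVR=0$, to which that theorem does not apply. The product of a paraboloid and a sphere is an example: there $v_\infty(R)\ge cR^2$ and $|B_R(o)|\le CR^{3/2}$ for large $R$.

\subsection{Main nonexistence results}
The statement one would like to have requires no hypothesis at infinity: $\ric\ge0$ and $\AVR(M)>0$ should imply existence for large volumes. This was left open in \cite[Section 1.4]{ABFP}. Conversely, \cite[Question 7]{Ant} asks whether such a manifold can have no isoperimetric regions at all. We settle both problems.

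\begin{thm}\label{thm:ric}
Let $n\ge3$ and $\theta\in(0,1)$. There is a smooth complete metric on $\R^n$ with $\ric>0$ and $\AVR=\theta$ that has no isoperimetric region of any volume. Its injectivity radius is positive, and its curvature tensor is bounded together with all its covariant derivatives.
\end{thm}

Under $\sect\ge0$ the Euclidean volume growth does suffice, and \cite[Question 8]{Ant} asks whether it can be weakened to noncollapsedness. It cannot be weakened to any slower rate of growth.

\begin{thm}\label{thm:sec}
Let $n\ge3$, and let $\mathcal V$ be a positive function with $\mathcal V(r)=o(r^n)$ as $r\to\infty$. There is a smooth, complete, noncollapsed convex hypersurface $M^n\subset\R^{n+1}$, with $0<\sect\le4$ and $|B_r(o)|\ge\mathcal V(r)$ for some $o\in M$ and all large $r$, that has no isoperimetric region of any volume.
\end{thm}

\subsection{Strategy of proof}
Theorem \ref{thm:ex} rests on a finite radius version of Brendle's isoperimetric inequality \cite{Br}. It could also be approached through the generalized existence and Heintze--Karcher estimates of \cite{APPS1}, but our argument takes place in $M$.

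Both counterexamples use scaling. The function $I^{n/(n-1)}$ is concave \cite{APPS1}, so at a fixed volume a slightly shrunken copy of a space is isoperimetrically better than the space itself. For Theorem \ref{thm:ric} we build a manifold that contains shrunken copies of all its compact subsets, up to errors of second order. The building blocks are perturbations of a product $\R\times\Sigma$ that create positive Ricci curvature and can be superposed. As in the example of Kasue and Washio \cite{KW}, recalled in \cite[Section 1.4]{ABFP}, the slowly decaying curvature of $\Sigma$ pays for positivity in the direction of $\R$.

For Theorem \ref{thm:sec} we build a convex hypersurface whose slices run slowly through a dense sequence in an open class of surfaces of revolution. Each slice is then beaten by later ones. The idea of a convex hypersurface whose slices improve at infinity comes from \cite{AG}, where the limit is a cone. Slow motion through a family of cross sections is in the spirit of Colding and Naber \cite{CN}.

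\subsection{Sharpness}
The restriction $n\ge3$ is necessary in both counterexamples, by \cite{Rit}. Theorem \ref{thm:ric} covers every possible positive value of the asymptotic volume ratio, since $\theta=1$ forces $M=\R^n$. In Theorem \ref{thm:sec} one cannot take $\mathcal V(r)=cr^n$, by \cite[Corollary 1.3]{ABFP}.

\subsection{Plan of the paper}
Section \ref{sec:pre} collects the auxiliary results. Theorems \ref{thm:ex}, \ref{thm:ric} and \ref{thm:sec} are proved in Sections \ref{sec:ex}, \ref{sec:ric} and \ref{sec:sec}, respectively.

\section{Definitions and auxiliary results}\label{sec:pre}

In this section $\ric\ge0$. We set $p:=(n-1)/n$ throughout the paper.

\subsection{Preliminaries on the isoperimetric profile}
The infimum defining $I(V)$ can be restricted to bounded open sets with smooth boundary \cite{FN}. By mollification, a bounded set of finite perimeter can be approximated in volume and perimeter by such sets inside any neighbourhood of its closure. The Bishop--Gromov theorem gives
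\begin{equation}\label{eq:BG}
I(|B_R(o)|)\le P(B_R(o))\le n|B_R(o)|/R .
\end{equation}

\begin{thm}[{\cite[Theorem 1.1]{APPS1}; see also \cite[Lectures 1 and 2]{Ant}}]\label{thm:conc}
If $M$ is noncollapsed and $\ric\ge0$, then $I$ is continuous on $[0,\infty)$ and positive on $(0,\infty)$, and $\psi:=I^{n/(n-1)}$ is concave.
\end{thm}

In this situation $I$ is nondecreasing. Define
\[
q(V):=\psi(V)/V,\qquad D(V):=\psi(V)-V\psi'_-(V),\qquad q_e:=(n\omega_n^{1/n})^{n/(n-1)} .
\]
By concavity, $D$ is nonnegative and nondecreasing, and
\begin{equation}\label{eq:D}
q(V')-q(V)=\int_{V'}^V\frac{D(s)}{s^2}\,ds\qquad\text{for $0<V'<V$.}
\end{equation}
In particular $q$ is nonincreasing, that is,
\begin{equation}\label{eq:sub}
I(sV)\ge s^pI(V)\qquad\text{for $0\le s\le1$.}
\end{equation}
We can also rewrite \eqref{eq:BG} as
\begin{equation}\label{eq:qball}
q(|B_R(o)|)\le q_e\Big(\frac{|B_R(o)|}{\omega_nR^n}\Big)^{1/(n-1)}\le q_e .
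\end{equation}

\subsection{An isoperimetric inequality at finite radius}
The next lemma follows from the argument of \cite{Br}, once the base point is chosen suitably.

\begin{lemma}\label{lem:abp}
Every nonempty bounded open set $E\subset M$ with smooth boundary contains a point $x_0$ such that
\[
|B_r(x_0)|\le|E|\Big(1+\frac{rP(E)}{n|E|}\Big)^n\qquad\text{for all $r>0$.}
\]
Consequently, for all $V,r>0$,
\begin{equation}\label{eq:abp}
I(V)\ge\frac nr\,V^p\Big(\inf_{x\in M}|B_r(x)|^{1/n}-V^{1/n}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Passing to the component with the least ratio of perimeter to volume, we may assume that $E$ is connected. Let $u\in C^\infty(\overline E)$ solve $\Delta u=P(E)/|E|$ in $E$, with outer normal derivative $1$ on $\partial E$. Let $x_0$ be a minimum point of $u$; it lies in $E$.

Given $z\in B_r(x_0)$, let $x$ minimize $ru+\frac12\dist(\cdot,z)^2$ over $\overline E$. Since $u(x)\ge u(x_0)$, we have $\dist(x,z)\le\dist(x_0,z)<r$. If $x$ belonged to $\partial E$, moving it by $s$ along the inner normal would change this function by at most $(\dist(x,z)-r)s+O(s^2)<0$. Hence $x\in E$.

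At such an interior minimum point $z=\Phi(x)$, where $\Phi:=\exp(r\nabla u)$, and the Jacobi field comparison of \cite[Section 2]{Br} gives $|\det D\Phi(x)|\le(1+r\Delta u(x)/n)^n$. The area formula concludes the proof.
\end{proof}

\subsection{Diameter of isoperimetric regions}
We identify an isoperimetric region with the support of the volume measure restricted to it. Estimates of the following kind are well known, see for instance \cite{LRV,APPS2}.

\begin{lemma}\label{lem:diam}
If $M$ is noncollapsed, then every isoperimetric region $E$ of volume $V$ has diameter at most $C(n)V/I(V)$.
\end{lemma}

\begin{proof}
Fix $x\in E$ and let $m(r):=|E\cap B_r(x)|/V$, which is positive for $r>0$. For almost every $r$,
\[
I(mV)+I((1-m)V)\le P(E\cap B_r(x))+P(E\setminus B_r(x))\le I(V)+2Vm'.
\]
By \eqref{eq:sub}, $2Vm'\ge I(V)\,(m^p+(1-m)^p-1)$. Since $(s^p+(1-s)^p-1)^{-1}$ is integrable on $(0,1)$, we get $m(r)=1$ for $r\ge C(n)V/I(V)$.
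\end{proof}

\section{Main isoperimetric existence result}\label{sec:ex}

\subsection{Proof of Theorem \ref{thm:ex}}
Let $E_i$ be a minimizing sequence of bounded sets of volume $V$. Fix $x_0\in N$ and let $U_L:=\R^k\times B^N_L(x_0)$. By \eqref{eq:crit} there are $L$ and $\beta$ such that
\[
|B_r(x)|\ge\beta>V\big(1+rI(V)/(nV)\big)^n\qquad\text{for all $x\notin U_L$.}
\]

We claim that $\liminf_i|E_i\cap U_{L+2}|>0$. Otherwise, along a subsequence, the coarea formula gives $L_i\in(L+1,L+2)$ such that the sets $F_i:=E_i\setminus U_{L_i}$ satisfy $|F_i|\to V$ and $\limsup_iP(F_i)\le I(V)$. Lemma \ref{lem:abp}, applied to smooth approximations of $F_i$ that are disjoint from $U_L$, then contradicts the choice of $\beta$.

Cover $U_{L+2}$ by the integer translates $Q$ of $[0,1]^k\times B_{L+2}^N(x_0)$. The Sobolev inequality for $BV$ functions, on a fixed bounded neighbourhood $Q'$ of $Q$, gives $|E_i\cap Q|^p\le C(P(E_i,Q')+|E_i\cap Q'|)$. Summing over the translates,
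\[
|E_i\cap U_{L+2}|\le C\,(P(E_i)+V)\,\sup_Q|E_i\cap Q|^{1/n}.
\]
Hence, up to translations along $\R^k$ and a subsequence, $E_i$ converges in $L^1_{\rm loc}$ to a set $E$ of volume $sV$, with $0<s\le1$.

As in \cite[Theorem 2.1]{RR}, choose $R_i\to\infty$ so slowly that $E_i\cap B_{R_i}(o)\to E$ in $L^1$, and such that cutting $E_i$ along $\partial B_{R_i}(o)$ adds perimeter $o(1)$. By lower semicontinuity, continuity of $I$ and \eqref{eq:sub},
\[
I(V)\ge P(E)+I((1-s)V)\ge\big(s^p+(1-s)^p\big)I(V).
\]
Thus $s=1$ and $P(E)=I(V)$. The last assertion of the theorem follows from \eqref{eq:BG}.\qed

\subsection{Proof of Corollary \ref{cor:ex}}
In (i), the convergence of the measures and the Bishop--Gromov inequality in the limit spaces give $v_\infty(r)\ge\theta'\omega_nr^n$ for all $r$. The inequality $|B_R(o)|<\theta'\omega_nR^n$ persists when $R$ increases. For each such $R$, Theorem \ref{thm:ex} applies with $r$ large. In (ii), take $r=R$.\qed

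\section{Nonexistence under positive Ricci curvature}\label{sec:ric}

Write the points of $\R^n$ as $x=(t,y)\in\R\times\R^{n-1}$, and let $r:=|y|$. Set
\[
\alpha:=\tfrac1{10},\qquad a:=\theta^{1/(n-2)},\qquad Q(z):=a+(1-a)(1+z^2)^{-\alpha/2}.
\]
Given smooth functions $\sigma,u$ on $\R^n$ that depend only on $(t,r)$, consider the metric
\begin{equation}\label{eq:metric}
g_{\sigma,u}:=e^{2u}\big(dt^2+dr^2+h^2g_{\mathbb S^{n-2}}\big),\qquad h:=r\,Q(re^\sigma).
\end{equation}
It is smooth across the axis $\{r=0\}$, because $Q$ is even and $Q(0)=1$. In this section $\nabla$ denotes Euclidean derivatives, and $c,C$ denote positive constants that depend only on $n$ and $\theta$.

\subsection{Building blocks}
A \emph{block} is a triple $b=(\tau,\ell,s)$ with $\tau\in\R$, $s\in[\frac12,1]$ and $\ell\ge s$. We associate to it the functions
\begin{gather*}
\rho_b:=\Big(\ell^2+r^2+\frac{(t-\tau)^2}{n-1}\Big)^{1/2},\qquad w_b:=(s^2+r^2)^{1/2},\\
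\sigma_b:=(\ell/\rho_b)^\alpha,\qquad u_b:=(s\ell)^\alpha\big(A\rho_b^{-2\alpha}-w_b^{2-\alpha}\rho_b^{-2-\alpha}\big).
\end{gather*}
The constant $A=A(n)\ge1$ is fixed in Lemma \ref{lem:block}. Since $c(1+r)\le w_b\le\rho_b$, we have
\begin{equation}\label{eq:block}
\begin{gathered}
|\nabla\sigma_b|\le C\sigma_b\rho_b^{-1},\qquad|\nabla^2\sigma_b|\le C\sigma_b\rho_b^{-2},\qquad 0\le u_b\le C\sigma_b\rho_b^{-\alpha},\\
|\nabla u_b|\le C\sigma_b\rho_b^{-1-\alpha},\qquad|\nabla^2u_b|\le C\sigma_b\rho_b^{-2}(1+r)^{-\alpha}.
\end{gathered}
\end{equation}
Moreover, every derivative of $\sigma_b$ and $u_b$ is bounded by a multiple of $\sigma_b$, uniformly in $b$.

\begin{lemma}\label{lem:block}
Let $L_\nu:=(n-1)\partial_t^2+\partial_r^2+\frac\nu r\partial_r$. If $A$ is large, then for every block $b$ and every $\nu\in[\frac45,n-2]$,
\[
-L_\nu u_b\ge c\,\sigma_b\rho_b^{-2}(1+r)^{-\alpha}.
\]
\end{lemma}

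\begin{proof}
We drop the index $b$. Direct computation gives
\begin{align*}
-L_\nu\rho^{-2\alpha}&=2\alpha\rho^{-2-2\alpha}\Big(2+\nu-(2+2\alpha)\frac{\rho^2-\ell^2}{\rho^2}\Big)\ge\frac3{25}\,\rho^{-2-2\alpha},\\
L_\nu w^{2-\alpha}&=(2-\alpha)w^{-\alpha}\Big(1+\nu-\alpha\frac{r^2}{w^2}\Big)\ge w^{-\alpha}.
\end{align*}
The remaining terms in $L_\nu(w^{2-\alpha}\rho^{-2-\alpha})$ are bounded by $C(n)w^{2-\alpha}\rho^{-4-\alpha}\le C(n)\rho^{-2-2\alpha}$. For $A$ large we obtain $-L_\nu u_b\ge(s\ell)^\alpha w^{-\alpha}\rho^{-2-\alpha}$.
\end{proof}

\subsection{Superposition of blocks}

\begin{prop}\label{prop:sup}
There are $\Lambda\ge1$ and $\eps\in(0,1)$ with the following property. Let $\{b_i\}$ be a nonempty, at most countable family of blocks, let $m_i>0$, and set
\begin{equation}\label{eq:conf}
\sigma=\sum_im_i\sigma_{b_i},\qquad u=\Lambda\sum_im_iu_{b_i}.
\end{equation}
If $\sigma\le\eps$ on $\R^n$, then $g:=g_{\sigma,u}$ has $\ric>0$ and $\AVR=\theta$. Moreover, $g$ is uniformly equivalent to the Euclidean metric, and each derivative of its coefficients is bounded.
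\end{prop}

\begin{proof}
The series converge smoothly on compact sets, and $\sigma$, $u$ and each of their derivatives are bounded. Since $a\le Q\le1$, the last assertion follows from \eqref{eq:metric}. We assume from now on that $\Lambda^2\eps\le1$.

\emph{Step 1: derivatives of $\sigma$ and $u$.} Define the positive continuous functions
\[
f:=\sum_im_i\sigma_{b_i}\rho_{b_i}^{-2},\qquad\lambda:=(1+r)^{-\alpha}f,\qquad\kappa:=(1+r)^{-2-\alpha}.
\]
Then $(1+r)^2f\le C\eps$, hence $\lambda\le C\eps\kappa$. By \eqref{eq:block} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:der}
|\nabla\sigma|^2\le C\eps f,\qquad|\nabla^2\sigma|\le Cf,\qquad|\nabla u|^2\le C\Lambda^2\eps\lambda\le C\lambda,\qquad|\nabla^2u|\le C\Lambda\lambda .
\end{equation}
In particular $r|\nabla\sigma|+r^2|\nabla^2\sigma|\le C\eps$.

\emph{Step 2: derivatives of $h$.} Let $Q_1:=zQ'$ and $Q_2:=zQ_1'$, evaluated at $z=re^\sigma$. Explicitly,
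\[
Q_1=-(1-a)\alpha z^2(1+z^2)^{-1-\alpha/2},\qquad Q_2=\frac{2-\alpha z^2}{1+z^2}\,Q_1 .
\]
Therefore
\[
cr^2\kappa\le-Q_1\le Cr^2\kappa,\qquad|Q_1|\le\alpha Q,\qquad|Q_2|\le2|Q_1|,\qquad Q_1+Q_2\le(1-\alpha)Q_1 .
\]
The derivatives of $h$ are
\begin{gather*}
h_r=Q+Q_1(1+r\sigma_r),\qquad h_t=rQ_1\sigma_t,\qquad h_{tt}=r(Q_1\sigma_{tt}+Q_2\sigma_t^2),\\
rh_{rr}=Q_1(1+2r\sigma_r+r^2\sigma_{rr})+Q_2(1+r\sigma_r)^2,\\
h_{rt}=Q_1(\sigma_t+r\sigma_{rt})+Q_2\sigma_t(1+r\sigma_r).
\end{gather*}
For $\eps$ small and $r>0$ it follows that $0<h_r\le1$, that $\nu:=(n-2)rh_r/h\in[\frac45,n-2]$, and that
\begin{equation}\label{eq:h}
-\frac{h_{rr}}h\ge c\kappa,\qquad\frac{|h_{rt}|}h\le Cr\kappa\sqrt{\eps f}\le C\sqrt{\eps\kappa\lambda},\qquad\frac{|h_{tt}|}h+\frac{h_t^2}{h^2}\le Cr^2\kappa f\le C\lambda .
\end{equation}

\emph{Step 3: Ricci curvature.} Let $\bar g:=e^{-2u}g$, and let $\xi$ be a $\bar g$-unit vector tangent to the spheres. On the $(t,r)$-plane, $\ric_{\bar g}$ equals $-(n-2)/h$ times the Hessian of $h(t,r)$. There are no mixed terms between this plane and the spheres, and
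\[
\ric_{\bar g}(\xi,\xi)=-\frac{h_{tt}+h_{rr}}h+(n-3)\frac{1-h_r^2-h_t^2}{h^2}.
\]
Moreover,
\[
\ric_g=\ric_{\bar g}-(n-2)(\mathrm{Hess}_{\bar g}u-du\otimes du)-\big(\Delta_{\bar g}u+(n-2)|du|^2\big)\bar g .
\]
On the $(t,r)$-plane $\mathrm{Hess}_{\bar g}u$ is the flat Hessian, while $\mathrm{Hess}_{\bar g}u(\xi,\xi)=(h_ru_r+h_tu_t)/h$. Note that $|u_r|/r\le|\nabla^2u|$ and $|h_tu_t|/h\le C\lambda$. By \eqref{eq:der}, \eqref{eq:h} and Lemma \ref{lem:block},
\begin{gather*}
\ric_g(\partial_t,\partial_t)\ge-L_\nu u-C\lambda\ge(c\Lambda-C)\lambda,\\
\min\{\ric_g(\partial_r,\partial_r),\ric_g(\xi,\xi)\}\ge c\kappa-C\Lambda\lambda\ge(c-C\Lambda\eps)\kappa,\\
|\ric_g(\partial_t,\partial_r)|\le C\sqrt{\eps\kappa\lambda}+C\Lambda\lambda\le C\Lambda\sqrt{\eps\kappa\lambda}.
\end{gather*}
Choose first $\Lambda$ so that $c\Lambda-C\ge1$, and then $\eps$ small. We obtain $\ric_g\ge c\min\{\lambda,\kappa\}\,\bar g$ for $r>0$, and hence everywhere by continuity.

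\emph{Step 4: volume growth.} Both $u$ and $Q-a$ lie between $0$ and $C(1+r)^{-\alpha}$. Since $g\ge dt^2+dr^2$, the $g$-ball $B_R(0)$ is contained in $\{|x|<R\}$. Conversely, if $|x|<1$ and $x$ is not on the axis, then the segment from $0$ to $Rx$ has length $R|x|+o(R)$, so $Rx\in B_R(0)$ for large $R$. The volume density $e^{nu}Q^{n-2}$ is bounded, and its value at $Rx$ tends to $a^{n-2}=\theta$. By dominated convergence $\AVR=\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ric}}
Let $\Lambda$ and $\eps$ be as in Proposition \ref{prop:sup}. For $j\ge0$ set $\delta_j:=2^{-j-3}\eps$ and $K_j:=\{|x|\le j\}$, and let
\[
\Phi_j(x):=(\tau_j,0)+e^{-\delta_j}x,
\]
where $\tau_j$ is to be chosen. We need two scaling properties, both immediate from the definitions. First, composition with $\Phi_j^{-1}$ turns the functions $\sigma_b,u_b$ of a block $(\tau,\ell,s)$ into those of $(\tau_j+e^{-\delta_j}\tau,\,e^{-\delta_j}\ell,\,e^{-\delta_j}s)$. Second,
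\begin{equation}\label{eq:scale}
\Phi_j^*\,g_{\sigma,u}=e^{-2\delta_j}\,g_{\sigma\circ\Phi_j-\delta_j,\;u\circ\Phi_j}.
\end{equation}

Let $(\sigma^0,u^0)$ be given by \eqref{eq:conf} with the single block $(0,1,1)$ and the weight $\eps/4$. Define inductively, with $b_j:=(\tau_j,\ell_j,1)$,
\[
\sigma^{j+1}:=\sigma^j+\sigma^j\circ\Phi_j^{-1}+\delta_j\sigma_{b_j},\qquad u^{j+1}:=u^j+u^j\circ\Phi_j^{-1}+\Lambda\delta_ju_{b_j}.
\]
Each pair $(\sigma^j,u^j)$ is a finite sum of the form \eqref{eq:conf}, because all the parameters $s$ that occur are at least $\exp(-\sum_i\delta_i)\ge\frac12$. In particular $\sigma^j$ and $u^j$ tend to zero at infinity.

The functions $\sigma_{b_j}\circ\Phi_j$ and $u_{b_j}\circ\Phi_j$ do not depend on $\tau_j$. As $\ell_j\to\infty$, they converge locally uniformly to $1$ and $0$, respectively. Thus, choosing first $\ell_j$ and then $\tau_j$ large, we can arrange that
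\begin{enumerate}
\item[(a)] $\sup\sigma^{j+1}\le\sup\sigma^j+2\delta_j$;
\item[(b)] $|\sigma^{j+1}-\sigma^j|+|u^{j+1}-u^j|\le\delta_j^2$ on $K_j\cup\bigcup_{i<j}\Phi_i(K_i)$;
\item[(c)] $|\sigma^{j+1}\circ\Phi_j-\delta_j-\sigma^j|+|u^{j+1}\circ\Phi_j-u^j|\le\delta_j^2$ on $K_j$.
\end{enumerate}
The limit $(\sigma,u)$ is a countable sum of the form \eqref{eq:conf}, and $\sigma\le\eps$ by (a). By Proposition \ref{prop:sup}, the metric $g:=g_{\sigma,u}$ is complete and has the required curvature, injectivity radius and asymptotic volume ratio.

By (b) and (c), $|\sigma\circ\Phi_j-\delta_j-\sigma|+|u\circ\Phi_j-u|\le3\delta_j^2$ on $K_j$. Since $|Q_1|\le\alpha Q$, identity \eqref{eq:scale} yields
\begin{equation}\label{eq:copy}
e^{-2\delta_j-C\delta_j^2}\,g\le\Phi_j^*g\le e^{-2\delta_j+C\delta_j^2}\,g\qquad\text{on $K_j$.}
\end{equation}

Suppose that $E$ is an isoperimetric region of volume $V$. By Lemma \ref{lem:diam}, it lies in the interior of $K_j$ for large $j$. By \eqref{eq:copy}, the volume $V_j$ of $\Phi_j(E)$ satisfies
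\[
V-V_j=nV\delta_j+O(\delta_j^2),\qquad q(V_j)\le\frac{P(\Phi_j(E))^{n/(n-1)}}{V_j}\le q(V)+O(\delta_j^2).
\]
On the other hand, $q(V_j)-q(V)\ge D(V_j)(V-V_j)/V^2$ by \eqref{eq:D}. Hence $D(V_j)\to0$. As $D$ is nonnegative and nondecreasing, it vanishes on $(0,V)$, and so $q$ is constant on $(0,V]$.

Since $g$ has bounded geometry, $\inf_x|B_r(x)|/(\omega_nr^n)\to1$ as $r\to0$. Letting first the volume and then $r$ tend to zero in \eqref{eq:abp}, we find $q(V)=q(0^+)\ge q_e$. But $\ric>0$ implies $|B_R(o)|<\omega_nR^n$ for all $R>0$, so $q(V)<q_e$ by \eqref{eq:qball}. This is a contradiction.\qed

\section{Nonexistence under positive sectional curvature}\label{sec:sec}

In this section, constants without an index depend only on $n$ and on the function $S_0$ fixed below. Constants with index $j$ may also depend on $S_1,\dots,S_{j+1}$.

We will use the following standard fact about an entire convex graph $Y^n\subset\R^{n+1}$ with principal curvatures at most $2$. There is $R_0=R_0(n)\le1$ such that every ball $B_{R_0}(x)\subset Y$ is contained in a graph over $T_xY$, of a function $f$ with $|\nabla f(\xi)|\le C|\xi|$. In particular $Y$ is uniformly noncollapsed. By \eqref{eq:abp} and the monotonicity of the profile, $I_Y(V)\ge c\min\{V^p,1\}$. Lemma \ref{lem:diam} then shows that every isoperimetric region $E\subset Y$ satisfies
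\begin{equation}\label{eq:diam}
\operatorname{diam}E\le \bar C\max\{|E|^{1/n},|E|\},\qquad \bar C=\bar C(n).
\end{equation}

\subsection{Model spaces}
Let $\mathcal S$ be the set of smooth odd functions $S:\R\to(-1,1)$ with $0<S'<1$. For $S\in\mathcal S$ define
\[
G_S(y):=\int_0^{|y|}\frac{S(r)}{\sqrt{1-S(r)^2}}\,dr,\qquad y\in\R^{n-1}.
\]
This is a smooth function with $\nabla^2G_S>0$. Its graph $\Sigma_S\subset\R^n$ has metric $(1-S^2)^{-1}dr^2+r^2g_{\mathbb S^{n-2}}$, and its principal curvatures $S'(r)$ and $S(r)/r$ lie in $(0,1)$. We set $X_S:=\R\times\Sigma_S\subset\R^{n+1}$. If $\sup S'<\gamma<1$, then $S(\cdot/\gamma)\in\mathcal S$, and $X_{S(\cdot/\gamma)}$ is the rescaled space $\gamma X_S$.

Fix $S_0\in\mathcal S$, concave on $[0,\infty)$ and with $S_0''$ bounded, that tends to $1$ so slowly that
\begin{equation}\label{eq:S0}
1-S_0(r)\ge\max\big\{r^{-1},\,(\mathcal V(r)/r^n)^{1/(n-2)}\big\}\qquad\text{for large $r$.}
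\end{equation}
Let $\mathcal S_0$ be the convex set of those $S\in\mathcal S$ that agree with $S_0$ outside a compact set. On any bounded interval, every $S\in\mathcal S$ agrees with some element of $\mathcal S_0$. By separability, we can choose $S_1,S_2,\ldots\in\mathcal S_0$ such that every $S\in\mathcal S$ is the locally uniform limit of a subsequence. For $j\ge0$, let $\mathcal K_j\subset\mathcal S_0$ be the segment joining $S_j$ to $S_{j+1}$.

\begin{lemma}\label{lem:large}
Let $S_*(r):=\tanh(r/2)\in\mathcal S$. For $V\ge1$,
\[
I_{X_{S_0}}(V)\ge cV^{3/5},\qquad I_{X_{S_*}}(V)\le CV^{5/9}.
\]
\end{lemma}

\begin{proof}
Write the metric of $\Sigma_{S_0}$ as $ds^2+h(s)^2g_{\mathbb S^{n-2}}$. The function $h$ is increasing and concave, $h(s)\le s$, and $h'=(1-S_0(h)^2)^{1/2}$. Hence $h(s)\ge sh'(s)\ge s(1-S_0(s))^{1/2}$.

A ball $B_r(x)\subset X_{S_0}$ contains all the points reached from $x$ by moving at most $r/4$ along $\R$, then between $r/8$ and $r/4$ radially outwards, and then at most $r/4$ along a sphere. Since $h(r/8)\ge h(r)/8$, we get
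\begin{equation}\label{eq:growth}
|B_r(x)|\ge cr^2h(r)^{n-2}\ge c\max\big\{r^{5/2},(r^n\mathcal V(r))^{1/2}\big\},
\end{equation}
where the second inequality holds for large $r$ by \eqref{eq:S0}. The first claim follows from \eqref{eq:abp} with $r=CV^{2/5}$.

Since $G_{S_*}=2\cosh(|y|/2)-2$, in $X_{S_*}$ we have $|B_R(0)|\le CR^2\log^{n-2}(2+R)\le CR^{9/4}$ for $R\ge1$. The second claim follows from \eqref{eq:BG}.
\end{proof}

The next lemma quantifies the gain that comes from shrinking. Set $\mu(V):=\min\{1,V^{2/n}\}$.

\begin{lemma}\label{lem:gain}
For every $j\ge0$ and $\overline V\ge1$ there is $\eta>0$ with the following property. For every $S\in\mathcal K_j$ there is $\widetilde S\in\mathcal S$ such that
\[
I_{X_{\widetilde S}}(V)\le(1-\eta\,\mu(V))\,I_{X_S}(V)\qquad\text{for $0<V\le\overline V$.}
\]
\end{lemma}

\begin{proof}
Let $q$ and $D$ refer to $X_S$. We first show that
\begin{equation}\label{eq:two}
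q_e-Cv^{2/n}\le q(v)\le q_e-c_jv^{2/n}\qquad\text{for $0<v\le1$.}
\end{equation}
The scalar curvature at the origin is $(n-1)(n-2)S'(0)^2>0$. As $\mathcal K_j$ is compact, $|B_R(0)|\le\omega_nR^n(1-c_jR^2)$ for small $R$, uniformly in $S\in\mathcal K_j$. The upper bound follows from \eqref{eq:qball} and the monotonicity of $q$.

The principal curvatures of $\Sigma_S$ tend to zero at infinity, so $v_\infty(r)=\omega_nr^n$ for the splitting $\R\times\Sigma_S$. Since $|B_R(0)|<\omega_nR^n$ for all $R$, Theorem \ref{thm:ex} shows that $X_S$ has isoperimetric regions of all volumes. By \eqref{eq:diam}, a region of small volume $v$ lies in a graph of slope at most $Cv^{1/n}$ over a tangent space. There the metric is Euclidean up to a factor $1+O(v^{2/n})$. The Euclidean isoperimetric inequality gives the lower bound for small $v$, and hence for $v\le1$ after enlarging $C$.

Choose $\beta\in(0,1)$ with $C\beta^{2/n}\le c_j/2$. By \eqref{eq:two} and \eqref{eq:D},
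\[
\tfrac12c_jv^{2/n}\le q(\beta v)-q(v)\le\frac{D(v)}{\beta v}\qquad\text{for $v\le1$.}
\]
Since $D$ is nondecreasing, $D(v)\ge c_j'\min\{v^{1+2/n},1\}$ for all $v>0$.

Finally, fix $\gamma<1$ such that $\sup S'<\gamma$ for all $S\in\mathcal K_j$, and let $\widetilde S:=S(\cdot/\gamma)$. The function $q$ of the space $\gamma X_S$ is $V\mapsto q(\gamma^{-n}V)$, and \eqref{eq:D} gives
\[
q(V)-q(\gamma^{-n}V)\ge(1-\gamma^n)\frac{D(V)}V\ge\frac{c_j'(1-\gamma^n)}{\overline V}\,\mu(V).
\]
As $q\le q_e$, the lemma follows.
\end{proof}

\subsection{A convex function with slowly varying slices}

\begin{lemma}\label{lem:slow}
Let $\eps_j$ and $d_j$, for $j\ge0$, be positive numbers. There are $0=T_0<T_1<\dots\to\infty$ and a smooth function $F(t,y)$ on $\R\times\R^{n-1}$ such that, with $J_0:=(-\infty,T_1)$ and $J_j:=[T_j,T_{j+1})$ for $j\ge1$:
\begin{enumerate}
\item[(a)] $\nabla^2F>0$;
\item[(b)] for $t\in J_j$, $F(t,\cdot)$ differs by a constant from $G_S$ for some $S\in\mathcal K_j$, and $S=S_j$ when $t=T_j$;
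\item[(c)] $|\partial_tF|+|\nabla\partial_tF|+|\nabla^2\partial_tF|\le\eps_j$ whenever $t$ is within distance $d_j$ of $J_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\eps_j$ decreases and $d_j$ increases. We take $L_j:=T_{j+1}-T_j>d_{j+1}$. It then suffices to prove the bound in (c) for $t\in J_j$, with $\eps_{j+1}$ in place of $\eps_j$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Let $\beta\in C_c^\infty((0,1))$ be nonnegative and equal to $1$ on $[\frac13,\frac23]$. Define
\[
H_j(s,y):=G_{(1-\chi(s))S_j+\chi(s)S_{j+1}}(y).
\]
The function $\partial_sH_j$ vanishes for $s\notin[\frac13,\frac23]$, and it does not depend on $y$ when $|y|$ is large. Hence it is bounded together with each of its derivatives, and $\nabla_y\partial_sH_j$ has compact support. Since $\nabla_y^2H_j>0$, there is $A_j>0$ such that
\[
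\nabla^2H_j+A_j\beta(s)\,ds\otimes ds\ge0 .
\]
For $t\in J_j$ set $F(t,y):=\varphi(t)+H_j((t-T_j)/L_j,y)$, where $\varphi'(+\infty)=0$ and
\[
\varphi''(t)=\zeta(t)+\sum_{i\ge0}A_iL_i^{-2}\beta\big((t-T_i)/L_i\big),
\]
with $\zeta$ smooth, positive and integrable. Then $F$ is smooth and satisfies (a) and (b).

On $J_j$, the contribution of $H_j$ to the left side of (c) is $O(1/L_j)$. The $i$-th term of the sum is supported in $J_i$, and its integral and $C^1$ norm are $O(1/L_i)$. The implied constants do not depend on the lengths. We choose each $L_i$ so large that these two contributions of index $i$ add up to at most $2^{-i-2}\eps_{i+1}$. Then we choose $\zeta$, for instance a locally finite sum of bump functions with small coefficients, such that $\zeta+|\zeta'|+\int_t^\infty\zeta\le\eps_{j+1}/2$ on $J_j$. This gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{thm:sec}}
Let $M\subset\R^{n+1}$ be the graph of the function $F$ from Lemma \ref{lem:slow}. The numbers $d_j\ge j+1$ and $\eps_j\to0$ will be chosen below. We always require $(1+d_j)\eps_j$ to be smaller than a suitable dimensional constant.

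Given $t_0\in J_j$, the graph $X$ of $(t,y)\mapsto F(t_0,y)$ is a translate of $X_S$ for some $S\in\mathcal K_j$. The diffeomorphism
\[
\Psi(t,y,z):=\big(t,\,y,\,z+F(t,y)-F(t_0,y)\big)
\]
maps $X$ onto $M$ and fixes the hyperplane $\{t=t_0\}$ pointwise. By Lemma \ref{lem:slow}(c),
\begin{equation}\label{eq:Psi}
|\nabla\Psi-\mathrm{Id}|+|\nabla^2\Psi|\le C(1+d)\eps_j\qquad\text{on $\{|t-t_0|\le d\}$, for $d\le d_j$.}
\end{equation}
Together with Lemma \ref{lem:slow}(a), this shows that the principal curvatures of $M$ lie in $(0,2]$. Hence $M$ is complete and noncollapsed, $0<\sect\le4$, and \eqref{eq:diam} holds in $M$.

\emph{Step 1: upper bounds for the profile.} We claim that
\begin{equation}\label{eq:upper}
I_M\le I_{X_S}\qquad\text{for every $S\in\mathcal S$.}
\end{equation}
Take a subsequence $S_{j_i}\to S$. The metrics of $X_{S_{j_i}}$ converge locally uniformly to that of $X_S$. Using \eqref{eq:Psi} with $t_0=T_{j_i}$, we can therefore transplant any bounded smooth subset of $X_S$ into $M$, changing its volume and perimeter arbitrarily little. The continuity of $I_M$ gives \eqref{eq:upper}. In particular $I_M(V)\le CV^{5/9}$ for $V\ge1$, by Lemma \ref{lem:large}.

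\emph{Step 2: large volumes.} On $\{t<T_{j+1}\}$ we have $|\partial_tF|\le1$ and $|\nabla_yF-\nabla G_{S_0}|\le C_j$. Hence the vertical projection between $M$ and $X_{S_0}$ is bi-Lipschitz on this region. Its constant does not depend on the sequences $(\eps_i)$ and $(d_i)$.

For $j=0$, this and \eqref{eq:growth} give $|B_r(o)|\ge cr^2h(r)^{n-2}\ge\mathcal V(r)$ for large $r$, where $o\in M$ is the point over the origin.

For general $j$, Lemma \ref{lem:large} shows that a compact set $E\subset M\cap\{t<T_{j+1}\}$ of volume $V\ge1$ has $P(E)\ge c_jV^{3/5}$. Since $\frac35>\frac59$, there is $V_j\ge1$, again independent of $(\eps_i)$ and $(d_i)$, such that no isoperimetric region of volume at least $V_j$ is contained in $\{t<T_{j+1}\}$.

We now fix $d_j:=j+1+\bar CV_j$. We let $\eta_j$ be the constant given by Lemma \ref{lem:gain} for $\overline V=V_j$. Only the numbers $\eps_j$ remain to be chosen.

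\emph{Step 3: the remaining volumes.} Suppose that $E\subset M$ is an isoperimetric region of volume $V$. Let $x\in E$ be a point where the coordinate $t$ attains its maximum $t_0$, and let $t_0\in J_j$. By Step 2, $V<V_j$, so $\operatorname{diam}E<d_j$ by \eqref{eq:diam}. Let $X$ and $\Psi$ be associated with $t_0$ as above.

We claim that a neighbourhood of $E$ embeds in $X$ with bi-Lipschitz constant at most $1+C_j\eps_j\mu(V)$. Choose $v_0=v_0(n)\in(0,1)$ such that $\bar Cv_0^{1/n}\le R_0/4$. If $V\ge v_0$, the embedding is $\Psi^{-1}$, by \eqref{eq:Psi}.

If $V<v_0$, write $X$ near $x$ as the graph of a function $f_0$ over the disc of radius $R_0$ in $T_xX$. The $C^3$ norm of $f_0$ is at most $C_j$, because $S''$ is uniformly bounded for $S\in\mathcal K_j$. Apply to $M$ a rotation about $x$, within $C\eps_j$ of the identity, that takes $T_xM$ to $T_xX$. By \eqref{eq:Psi} and the implicit function theorem, the rotated hypersurface is the graph of a function $f$ over the disc of radius $R_0/2$, and $\|f-f_0\|_{C^2}\le C_j\eps_j$. Both gradients vanish at the origin. Thus at a point $\xi$ the two metrics differ by
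\[
|df\otimes df-df_0\otimes df_0|\le|\nabla f-\nabla f_0|\,(|\nabla f|+|\nabla f_0|)\le C_j\eps_j|\xi|^2 .
\]
Since $|\xi|\le\bar CV^{1/n}$ on $E$, the claim follows.

The image of $E$ in $X$ has the same volume and perimeter as $E$, up to factors $1+O(\eps_j\mu(V))$. By \eqref{eq:sub} and the monotonicity of $I_X$, and then by \eqref{eq:upper} and Lemma \ref{lem:gain},
\[
I_X(V)\le\big(1+C_j\eps_j\mu(V)\big)I_M(V)\le\big(1+C_j\eps_j\mu(V)\big)\big(1-\eta_j\mu(V)\big)I_X(V).
\]
Here $C_j$ and $\eta_j$ do not depend on the sequence $(\eps_i)$. We choose $\eps_j<\eta_j/C_j$ for every $j$. The last inequality is then impossible, so $M$ has no isoperimetric region.\qed

\end{document}
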